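\documentclass[12pt,reqno]{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\usepackage[margin=1.05in]{geometry}

\def\R{{\mathbb{R}}}
\def\Z{{\mathbb{Z}}}
\def\T{{\mathbb{T}}}
\def\al{\alpha}
\def\eps{\varepsilon}
\def\les{\lesssim}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Energy-critical defocusing NLS]{Global well-posedness of the energy-critical defocusing NLS on $\R^{d-3}\times M^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the defocusing energy-critical equation
\[
(i\partial_t+\Delta)u=|u|^{4/(d-2)}u
\]
is globally well-posed in $H^1(\R^{d-3}\times M)$, for data of any size, in every dimension $d\geq4$ and for every complete three-manifold $M$ of bounded geometry.
\end{abstract}
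\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a smooth, connected, complete Riemannian manifold of dimension three, without boundary. Assume that $M$ has bounded geometry: its injectivity radius is positive, and its curvature tensor is bounded together with each covariant derivative. All closed three-manifolds qualify. For $d\geq4$ we study the initial-value problem
\begin{equation}\label{nls}
(i\partial_t+\Delta)u=|u|^{4/(d-2)}u,\qquad u(0)=\phi,
\end{equation}
on the Riemannian product $X:=\R^{d-3}\times M$. The mass and the energy of a solution are
\begin{equation}\label{cons}
\int_X|u(t)|^2,\qquad E(u(t)):=\frac12\int_X|\nabla u(t)|^2+\frac{d-2}{2d}\int_X|u(t)|^{2d/(d-2)}.
\end{equation}

\begin{theorem}\label{main} (Main theorem)
Let $d\geq4$. For every $\phi\in H^1(X)$, problem \eqref{nls} has exactly one solution $u\in C(\R:H^1(X))$ which belongs to $Y^1(I)$ for all compact intervals $I$. It conserves the quantities \eqref{cons}, and
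\[
\sup_{|I|\leq1}\big(\|u\|_{Y^1(I)}+\|u\|_{L^{2(d+2)/(d-2)}(I\times X)}\big)\leq C(X,\|\phi\|_{H^1}).
\]
For every $T<\infty$ the map $\phi\mapsto u$ is continuous from $H^1(X)$ to $Y^1([-T,T])$. On bounded subsets of $H^1(X)$ it is Lipschitz from $L^2$ to $C([-T,T]:L^2)$.
\end{theorem}

The space $Y^1(I)\subseteq L^\infty(I:H^1)$, defined in section \ref{prelim}, is a dyadic version of a space of Herr--Tataru--Tzvetkov \cite{HTT1,HTT2}. The case $d=4$, $M=\T^3$ is the theorem of Ionescu and Pausader \cite{IP1}. Theorem \ref{main} extends it to an arbitrary cross-section and to any number of Euclidean directions. Nothing is assumed about the sign of the curvature, the geodesic flow or the spectrum. Since $M$ need not be compact, the theorem also covers $\R^{d-n}\times M'$ for every complete $M'$ of bounded geometry and dimension $n\leq3$.

On $\R^d$ the large-data problem was solved in \cite{CKSTT,RV,Vi}, and we use the last two results without reproving them. Large-data theorems for tori and flat waveguides appear in \cite{IP1,IP2,HP,Zh1,Zh2,Yu}. Kwak \cite{Kw}, building on \cite{KK}, treated $\T^d$ in all dimensions. Curved examples include $\mathbb S^3$ \cite{PTW} and the hyperbolic spaces \cite{IPS,ZZZ}. On $\R\times\mathbb S^3$, Deng, Zhang and Zhao \cite{DZZ} obtained small-data global well-posedness and left large data open. These works all use the explicit spectral theory of the manifold. For small-data scattering on products see \cite{TV,Lu}.

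On a general $M$, dispersion at frequency $N$ is available only for a time $N^{-1}$, by the work of Burq--G\'erard--Tzvetkov \cite{BGT}. Adding up these short intervals loses derivatives, as in the bilinear estimates of \cite{Ha,Pl}, and a critical problem allows no loss. We recover the loss from the Euclidean factor. The proof has three parts.

\begin{enumerate}
\item A weighted estimate. We show in section \ref{local} that if $v\in Y^1$, then the potential $|v|^{4/(d-2)}$ is integrable against $|u|^2$ for $u\in Y^0$ and against $|\nabla u|^2$ for $u\in Y^1$. This gives the whole local theory, although the nonlinearity is not a polynomial when $d\geq5$.

\item Counting concentration points. In sections \ref{eucl} and \ref{proof} each concentration point produces a Euclidean solution, whose incoming wave is already present in the initial data. Bessel's inequality bounds the number of such solutions. Euclidean frames and the extinction lemma come from \cite{IPS,IP1,IP2}. The use of weak limits and their scattering data in place of perturbation theory is an idea of Kwak \cite{Kw}.

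\item Linear estimates, in sections \ref{cross}--\ref{last}. When two waves have close Euclidean velocities, we freeze the Euclidean variable and use the short-time theory on $M$. Otherwise we use transversality. For $d\geq5$ the exponent needed is exactly the endpoint of Tao's bilinear restriction theorem \cite{T2} for waves on $\R^{d-3}$. We prove an asymmetric form of that theorem. We then pass below its endpoint by showing, with the fractal estimate of Du and Zhang \cite{DZ}, that a wave cannot stay concentrated in the cross-section.
\end{enumerate}

Some bound on the dimension of the cross-section is necessary for this approach. On $\R^{d-n}\times\mathbb S^n$, a fixed Gaussian times a normalized highest weight harmonic of degree $N$ violates \eqref{S1} below when $n\geq6$, since the left side is then of size $N^{(n-1)/(2d)}$. We do not settle general cross-sections of dimension $n\geq4$, nor the case in which the Euclidean factor is replaced by a torus.

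\section{Preliminaries}\label{prelim}

Points of $X$ are written $z=(x,y)$, and
\[
m:=d-3,\qquad \al:=\frac4{d-2}=\frac4{m+1},\qquad q:=2+\al,\qquad q_*:=\frac{2(d+2)}{d-2},\qquad F(u):=|u|^\al u.
\]
Thus $H^1(X)\subseteq L^q(X)$. Implicit constants may depend on $X$. The exponent $\delta>0$ depends only on $d$ and may decrease from line to line. By the scaling symmetry we may multiply the metric by a large constant. We may therefore assume that normal coordinates exist on all balls of radius $100$, and that in them the metric is close to the Euclidean one and has uniformly bounded derivatives.

A function has \emph{frequency in} $S\subseteq[0,\infty)$ if it is in the range of $\mathbf 1_S(\sqrt{-\Delta})$. Its $y$-frequency is defined in the same way through $\sqrt{-\Delta_M}$, and its $x$-frequencies form the support of its Fourier transform in $x$. Fix a smooth even $\eta:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For dyadic $N\geq1$ let $P_{\leq N}:=\eta(\sqrt{-\Delta}/N)$, $P_1:=P_{\leq1}$, and $P_N:=P_{\leq N}-P_{\leq N/2}$ if $N\geq2$.

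For $0<r\leq1$, $p\geq2$ and $k\leq2$, interior elliptic regularity gives
\begin{equation}\label{ell}
r^k\|\nabla^kf\|_{L^\infty(B(z,r))}\les r^{-d/p}\sum_{j=0}^dr^{2j}\|\Delta^jf\|_{L^p(B(z,2r))}.
\end{equation}
We can cover $X$ by balls of radius $r$ whose doubles overlap boundedly, so
\begin{equation}\label{ell2}
r^k\|\nabla^kf\|_{L^p}\les\sum_{j=0}^dr^{2j}\|\Delta^jf\|_{L^p}.
\end{equation}
Bernstein's inequality $\|\nabla^kf\|_{L^\infty}\les N^{k+d/2}\|f\|_{L^2}$, for $f$ of frequency $\les N$, also follows from \eqref{ell}. The same statements hold on $M$, with $3$ in place of $d$.

\begin{lemma}\label{loc}
If $N\geq2$ and $R\geq1$ then
\[
|P_Nf(z)|\les N^{d/2}\big(\|f\|_{L^2(B(z,R/N))}+(RN)^{-1}\|\nabla f\|_{L^2}\big).
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{loc}]
Write $P_N=\lambda^2\mu(\lambda)$, with $\lambda=\sqrt{-\Delta}/N$ and $\mu\in C_0^\infty$ even. Define $\mu_R$ by $\widehat{\mu_R}(s)=\eta(2s/R)\widehat\mu(s)$. By finite speed of propagation for the wave equation, $(\lambda^2\mu_R(\lambda)f)(z)$ depends only on $f|_{B(z,R/N)}$. The symbols $\lambda^2\mu_R$ and $R\lambda(\mu-\mu_R)$ are bounded in the Schwartz class. By \eqref{ell} they define operators from $L^2$ to $L^\infty$ of norm $\les N^{d/2}$.
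\end{proof}

{\bf Function spaces.} Let $I$ be a compact interval. For right-continuous $u:I\to L^2(X)$ and $s\in\{0,1\}$ set
\begin{align*}
\|u\|_{V(I)}&:=\sup_{t\in I}\|u(t)\|_{L^2}+\sup_{t_0<\dots<t_n}\Big(\sum_j\|e^{-it_j\Delta}u(t_j)-e^{-it_{j-1}\Delta}u(t_{j-1})\|_{L^2}^2\Big)^{1/2},\\
\|u\|_{Y^s(I)}^2&:=\sum_NN^{2s}\|P_Nu\|_{V(I)}^2,\qquad\qquad
\|u\|_{Z(I)}^q:=\sum_NN^2\|P_Nu\|_{L^q(I\times X)}^q.
\end{align*}
Note that $\|u\|_{Z(I)}^q$ is additive in $I$. We need two standard facts, see \cite{HHK,HTT1}.

First, if $\|u\|_{V(I)}\leq1$ then $u$ has a \emph{step decomposition} $u=\sum_{n\geq0}u_n$. For each $n$ the interval $I$ splits into $\les4^n$ subintervals, on each of which $u_n$ is a free solution of norm $\les2^{-n}$ with the same frequency localization as $u$. To obtain it, stop $e^{-it\Delta}u$ each time it has moved by $2^{-n}$, and subtract consecutive approximations.

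Second, for $I=[a,b]$ and $G\in L^\infty(I:H^{-1})$,
\begin{equation}\label{dual}
\Big\|\int_a^te^{i(t-t')\Delta}G(t')\,dt'\Big\|_{Y^s(I)}\les\sup_h\Big|\int_I\langle G,(1-\Delta)^sh\rangle\,dt\Big|,
\end{equation}
where $h$ has bounded frequency and $\|h\|_{Y^s(I)}\leq1$. To see this, build a piecewise free $h$ from the increments which occur on the left.

{\bf Definition of solutions.} A solution on $I$ is a function in $C(I:H^1)\cap Y^1(I)$ which satisfies the Duhamel formula for $(i\partial_t+\Delta)u=F(u)$ in $H^{-1}$.

{\bf Dispersive estimates on $X$.} The next two propositions are proved in sections \ref{cross}--\ref{last}. In both, $|I|\leq1$.

\begin{proposition}\label{Stric} (Strichartz estimates)
Let $u=e^{it\Delta}f$, where $f$ has frequency $\leq2N$ and $\|f\|_{L^2}\leq1$. Then, for $0<\beta\leq1$,
\begin{align}
\|u\|_{L^q(I\times X)}&\les N^{2/d},\label{S1}\\
\|\min(|u|,\beta N^{d/2})\|_{L^q(I\times X)}&\les N^{2/d}(\beta+|I|+N^{-1})^\delta.\label{S2}
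\end{align}
If $d\geq5$, there is $p=p(d)\in(2,q)$ such that
\begin{equation}\label{S3}
\|u\|_{L^p(I\times X)}\les N^{d/2-(d+2)/p}.
\end{equation}
\end{proposition}

\begin{proposition}\label{HL} (High-low interactions)
Let $L\geq N$. Let $u,v$ be free solutions of $L^2$ norm at most $1$, with frequencies in $[L/2,2L]$ and $[0,2N]$ respectively. Then
\begin{equation}\label{hl}
\int_{I\times X}|v|^\al\big(|u|^2+L^{-2}|\nabla u|^2\big)\les N^\al\theta^\delta,\qquad\theta:=\frac NL+\frac1N.
\end{equation}
\end{proposition}

\begin{lemma}\label{transfer}
Let $|I|\leq1$. If $v$ has frequency $\leq2N$ and $\|v\|_{V(I)}\leq1$ then, with norms over $I\times X$,
\begin{gather}
\|v\|_{L^q}+N^{-1}\|\nabla v\|_{L^q}\les N^{2/d},\label{V1}\\
\|v\|_{L^q}\les N^{2/d}\big(N^{-d/2}\|v\|_{L^\infty}+|I|+N^{-1}\big)^\delta.\label{V2}
\end{gather}
The bound \eqref{hl} holds for all $u,v$ in the unit ball of $V(I)$ with the stated frequencies. Finally,
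\begin{equation}\label{V3}
\|u\|_{Z(I)}+\|u\|_{L^{q_*}(I\times X)}\les\|u\|_{Y^1(I)}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{transfer}]
Take step decompositions. By \eqref{S1}, $\|v_n\|_{L^q}\les N^{2/d}2^{-2n/d}$, and \eqref{ell2} gives the corresponding bound for the gradient. This proves \eqref{V1}. For \eqref{V2}, use $|v|\leq\sum_n\min(|v_n|,\|v\|_{L^\infty})$. Estimate each term by the better of the previous bound and \eqref{S2}, which loses a factor of at most $4^n$.

Let $Q(v,u)$ be the square root of the left side of \eqref{hl}. It is subadditive in each argument, since $\al\leq2$. If $v_{n,k}$ are the free solutions which make up $v_n$, Khintchine's inequality gives
\[
|v_n|^\al\leq\Big(\sum_k|v_{n,k}|^2\Big)^{\al/2}\les\mathbb E\Big|\sum_k\pm v_{n,k}\Big|^\al.
\]
Apply Proposition \ref{HL} and sum over the steps of $u_j$. This gives $Q(v_n,u_j)^2\les N^\al\theta^\delta$. We also have $Q(v_n,u_j)^2\les N^\al\theta^{-2}2^{-\delta(n+j)}$. This follows from H\"older's inequality and the $L^q$ bounds if $L\leq N^2$, and from $\|v_n\|_{L^\infty}\les N^{d/2}2^{-n}$ if $L>N^2$. Take a geometric mean with small weight on the second bound, and sum in $n,j$.

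The $Z$ bound in \eqref{V3} follows from \eqref{V1}. If $\|u\|_{Y^1}=1$ and $S:=\sum_NN^2|P_Nu|^q$, then pointwise
\[
|u|\les\sum_N\min\big(N^{(d-2)/2},(S/N^2)^{1/q}\big)\les S^{1/q_*}.
\]
Since $\int S=\|u\|_Z^q$, this completes the proof.
\end{proof}

\section{Local well-posedness and stability theory}\label{local}

Write $D^0u:=u$, $D^1u:=(u,\nabla u)$ and $\gamma:=\al/2\leq1$.

\begin{lemma}\label{weight}
Let $|I|\leq1$, $s\in\{0,1\}$, $\|v\|_{Y^1(I)}\leq1$ and $\|u\|_{Y^s(I)}\leq1$. Then
\[
\big\||v|^\gamma D^su\big\|_{L^2(I\times X)}\les\big(|I|+\|v\|_{Z(I)}\big)^\delta.
\]
When $s=1$, one may replace $\|v\|_{Z(I)}$ by $\|u\|_{Z(I)}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{weight}]
Put $v_N:=P_Nv$, $U_L:=D^sP_Lu$ and $c_L:=L^s\|P_Lu\|_V$. Then $\zeta_L:=L^{-2/d}\|U_L\|_{L^q}\les c_L$. By H\"older's inequality and Lemma \ref{transfer},
\begin{align}
\||v_N|^\gamma U_L\|_{L^2}&\leq(L/N)^{2/d}\big(N^{2/q}\|v_N\|_{L^q}\big)^\gamma\zeta_L\les(L/N)^{2/d}c_L&&\text{for all }L,\label{w1}\\
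\||v_N|^\gamma U_L\|_{L^2}&\les(N/L+1/N)^\delta c_L&&\text{for }L>N.\label{w2}
\end{align}
Fix $B\geq2$ and use $|v|^\gamma\leq\sum_N|v_N|^\gamma$.

(I) The frequencies $L>N^2$. The weight $W:=\max(|v_N|,N^{-1})^\al$ satisfies $W+|\nabla W|\les N^C$. For $N^2<L\leq L'$ we have
\[
\Big|\int_{I\times X}W\,U_L\cdot\overline{U_{L'}}\Big|\les\min\big(N^{-\delta},N^CL/L'\big)c_Lc_{L'}.
\]
The first bound comes from \eqref{w2}. The second comes from one integration by parts; when $s=0$, first write $U_{L'}=\Delta\Delta^{-1}U_{L'}$. Schur's test and the bound $|v_N|^\gamma\les N$ give
\[
\sum_N\Big\||v_N|^\gamma\sum_{L>N^2}U_L\Big\|_{L^2}\les\sum_N\min(N^{-\delta},N|I|^{1/2})\les B^{-\delta}+B|I|^{1/2}.
\]

(II) The frequencies $L\leq N^2$. Fix the ratio $\lambda=L/N$ and let $\kappa:=\min(\lambda,1/\lambda)$. Put $G_N:=|v_N|^\gamma|U_{\lambda N}|$ for $1\leq\lambda N\leq N^2$. By \eqref{w1} and \eqref{w2},
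\[
\sum_N\|G_N\|_{L^2}^2\les\min\big(\kappa^\delta,\kappa^{-1}\|v\|_Z^\al\|\zeta\|_{\ell^q}^2\big).
\]
For $N\leq N'$ we pair the factors differently:
\[
\int G_NG_{N'}\leq\||v_N|^\gamma U_{\lambda N'}\|_{L^2}\||v_{N'}|^\gamma U_{\lambda N}\|_{L^2}\les(\lambda N/N')^{2/d}c_{\lambda N}c_{\lambda N'}.
\]
Use this when $N'/N>B\kappa^{-2}$, and Cauchy--Schwarz otherwise. Then
\[
\Big\|\sum_NG_N\Big\|_{L^2}^2\les\log(B/\kappa)\sum_N\|G_N\|_{L^2}^2+(\kappa/B)^{2/d}.
\]

Summing over $\lambda$ and adding (I), we obtain
\[
\||v|^\gamma D^su\|_{L^2}\les B^{-\delta}+B\big(|I|^{1/2}+\|v\|_Z^\gamma\|\zeta\|_{\ell^q}\big).
\]
Optimizing in $B$ proves the first claim. If $s=1$, then \eqref{ell2} with $r=\eps/L$ gives $\zeta_L\les\eps^{-1}\|u\|_Z+\eps$ for every $\eps\leq1$. Since $\|\zeta\|_{\ell^2}\les1$, it follows that $\|\zeta\|_{\ell^q}\les\|u\|_Z^{1/d}$. This proves the second claim.
\end{proof}

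Define
\[
\nu_I(v):=\max_{s\in\{0,1\}}\ \sup_{\|h\|_{Y^s(I)}\leq1}\int_{I\times X}|v|^\al|D^sh|^2.
\]
By Lemma \ref{weight}, $\nu_I(v)\les\|v\|_{Y^1}^\al$. Moreover $\nu_I(v)\to0$ as $|I|+\|v\|_{Z(I)}\to0$, uniformly on bounded subsets of $Y^1(I)$. Let $\mathcal I$ denote the Duhamel integral in \eqref{dual}. The chain rule and Cauchy--Schwarz give
\begin{align}
\|\mathcal IF(u)\|_{Y^1}&\les\nu_I(u)^{1/2}\||u|^\gamma D^1u\|_{L^2}\leq\nu_I(u)\|u\|_{Y^1},\label{N1}\\
\|\mathcal I(F(u)-F(v))\|_{Y^0}&\les(\nu_I(u)+\nu_I(v))\|u-v\|_{Y^0}.\label{N0}
\end{align}
We also note that the real differential of $F$ satisfies
\begin{equation}\label{hold}
|F'(u)-F'(v)|\les|u-v|^\gamma(|u|+|v|)^\gamma.
\end{equation}

\begin{proposition}\label{lwp}
(i) Every $\phi\in H^1(X)$ is the initial value of a solution on some interval $[0,T]$. Solutions are determined by their initial values, and they conserve mass and energy.

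(ii) For every $R$ there is $\eps_0=\eps_0(R)>0$ with the following property. If $u$ is a solution on $I=[a,b]$ with $\|u(a)\|_{H^1}\leq R$, $|I|\leq\eps_0$ and $\|u\|_{Z(I)}\leq\eps_0$, then $\|u\|_{Y^1(I)}\les R$.

(iii) If $u_k,u$ are solutions on $I=[a,b]$, $|I|\leq1$, with $Y^1$ norms at most $R$, then
\[
\|u_k-u\|_{Y^0(I)}\les_R\|u_k(a)-u(a)\|_{L^2}.
\]
If in addition $u_k(a)\to u(a)$ in $H^1$, then $u_k\to u$ in $Y^1(I)$.
\end{proposition}

\begin{proof}[Proof of Proposition \ref{lwp}]
We begin with (iii), which contains uniqueness. Split $I$ into $O_R(1)$ intervals $J$ on which $\nu_J(u)+\nu_J(u_k)$ is small. The $Y^0$ bound follows from \eqref{N0}. On each $J$, \eqref{dual} and \eqref{hold} give, after absorbing a small term,
\[
\|u_k-u\|_{Y^1(J)}\les_R\|(u_k-u)(\min J)\|_{H^1}+\||u_k-u|^\gamma D^1u\|_{L^2(I\times X)}.
\]
By Lemma \ref{weight} and Bernstein's inequality, for every $K$ the last term is
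\[
\les_R\|u-P_{\leq K}u\|_{Y^1}+C_K\|u_k-u\|_{L^\infty L^2}^\gamma.
\]
It therefore tends to zero, and (iii) follows.

For existence we contract in a weaker metric, as in Kato \cite{Ka}. Given a small $\eps$, choose $u_0=e^{it\Delta}P_{\leq K}\phi$ with $\|e^{it\Delta}\phi-u_0\|_{Y^1}\leq\eps$. Let $I=[0,T]$. The set of $u\in C(I:H^1)$ with $\|u-u_0\|_{Y^1(I)}\leq2\eps$ is complete for the $Y^0$ distance. We have $u_0\in L^\infty_{t,z}$ and $D^1u_0\in L^\infty_tL^q_z$. Hence, uniformly on this set as $T\to0$,
\[
\nu_I(u)\les\eps^\al+o(1),\qquad\||u|^\gamma D^1u\|_{L^2}\les\eps^{1+\gamma}+o(1).
\]
By \eqref{N1} and \eqref{N0}, $u\mapsto e^{it\Delta}\phi-i\mathcal IF(u)$ is a contraction of the set if $\eps$, and then $T$, are small.

Mass is conserved because $u\in C(I:H^1)\cap C^1(I:H^{-1})$. For the energy, put $u_N:=P_{\leq N}u$ and $G_N:=P_{\leq N}F(u)-F(u_N)$. The increment of $E(u_N)$ over $I$ is at most
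\[
\Big|\int_I\langle F(u_N),G_N\rangle\Big|+\Big|\int_I\langle\nabla P_{\leq N}u_N,F'(u)\nabla u\rangle-\int_I\langle\nabla u_N,F'(u_N)\nabla u_N\rangle\Big|.
\]
Now $u_N\to u$ in $Y^1$. So $F(u_N)\to F(u)$ in $L^2(I\times X)$ by \eqref{V3}, and the first term tends to zero. The other two integrals have the same limit, by Lemma \ref{weight} and \eqref{hold}. This proves (i).

Each function $e^{-it\Delta}P_Nu$ is Lipschitz in $t$, so $\|u\|_{Y^1([a,t])}$ is continuous in $t$. Part (ii) follows from \eqref{N1} by a continuity argument.
\end{proof}

\section{Euclidean approximations}\label{eucl}

The following result is due to Ryckman--Visan \cite{RV} for $d=4$ and to Visan \cite{Vi} for $d\geq5$.

\begin{theorem}\label{RVV}
Every element of $\dot H^1(\R^d)$ is the initial value of a solution $U\in C(\R:\dot H^1(\R^d))$ of $(i\partial_s+\Delta)U=F(U)$ which conserves the energy and satisfies $\|U\|_{L^{q_*}(\R\times\R^d)}\leq C(E)$ whenever $E(U)\leq E$. The function $e^{-is\Delta}U(s)$ converges in $\dot H^1$ as $s\to\pm\infty$.
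\end{theorem}

A \emph{frame} is a sequence $(N_k,t_k,z_k)$, with $N_k\to\infty$ dyadic, $t_k\in\R$ and $z_k\in X$. Two frames are \emph{equivalent} if
\[
|\log(N_k/N_k')|+N_k^2|t_k-t_k'|+N_k\dist(z_k,z_k')
\]
is bounded, and \emph{orthogonal} if it tends to infinity. Given a frame, identify the tangent space at $z_k$ isometrically with $\R^d$ and put $\Phi_k(w):=\exp_{z_k}(w/N_k)$ for $|w|<N_k$. For functions $u_k$ on $X$ and $\psi\in C_0^\infty(\R^d)$ define, for large $k$,
\[
U_k(s,w):=N_k^{-\frac{d-2}2}u_k(t_k+N_k^{-2}s,\Phi_k(w)),\quad
\psi_k:=N_k^{\frac{d-2}2}\psi\circ\Phi_k^{-1},\quad
h_k(t):=e^{i(t-t_k)\Delta}\psi_k.
\]
Clearly $\|h_k(t)\|_{H^1}\to\|\psi\|_{\dot H^1}$.

\begin{lemma}\label{comp}
Let $\rho\in\{0,1\}$, and let $u_k\in C(I_k:H^1)$ solve $(i\partial_t+\Delta)u_k=\rho F(u_k)$ on compact intervals $I_k\ni t_k$. Assume that $\|u_k\|_{L^\infty H^1}\leq R$ and that $\rho\|u_k\|_{L^{q_*}(I_k\times X)}$ is bounded. After passing to a subsequence, there is a global Euclidean solution $U$ of the same equation, given by Theorem \ref{RVV} if $\rho=1$, with $\|U(0)\|_{\dot H^1}\leq R$ and the following property. If $s_k\to s\in\R$ and $\sigma_k:=t_k+N_k^{-2}s_k\in I_k$, then
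\[
U_k(s_k)\to U(s)\text{ in }L^2_{loc},\qquad\langle u_k(\sigma_k),\psi_k\rangle_{H^1}\to\langle U(s),\psi\rangle_{\dot H^1}\quad\text{for all }\psi\in C_0^\infty.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{comp}]
We may assume that the rescaled time intervals converge to an interval $I^*\ni0$. The function $U_k$ solves the equation for a metric which tends to the Euclidean one in $C^\infty_{loc}$. The norms $\|\nabla U_k(s)\|_{L^2}$ and $\|U_k(s)\|_{L^q}$ are bounded, and $\partial_sU_k$ is bounded in $L^\infty H^{-1}_{loc}$. Extend $U_k$ continuously by constants in $s$. By the theorems of Rellich and Arzel\`a--Ascoli, a subsequence converges in $C_{loc}(\R:L^r_{loc})$ for all $r<q$.

The limit $U'\in L^\infty\dot H^1$ is weakly continuous and solves the Euclidean equation on $I^*$, so it satisfies the Duhamel formula. Let $U$ be the global solution with $U(0)=U'(0)$. It suffices to show that $U=U'$ on $I^*$, which is clear if $\rho=0$.

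If $\rho=1$, then $U'\in L^{q_*}(I^*\times\R^d)$, and $U-U'$ is the Duhamel integral of a function in $L^\infty L^{2d/(d+2)}$. By the endpoint Strichartz estimate \cite{KT}, $U-U'\in L^{2(d+2)/d}$ on bounded time intervals. On an interval at one end of which $U=U'$,
\[
\|U-U'\|_{L^{2(d+2)/d}}\les\big(\|U\|_{L^{q_*}}^\al+\|U'\|_{L^{q_*}}^\al\big)\|U-U'\|_{L^{2(d+2)/d}}.
\]
Subdividing $I^*$ finishes the proof.
\end{proof}

\begin{lemma}\label{ext}
(i) For every $\eps>0$ there is $S_0=S_0(\eps,\psi)$ such that $\limsup_k\|h_k\|_{Z(I_k)}\leq\eps$ whenever $|I_k|\to0$ and $\dist(t_k,I_k)\geq S_0N_k^{-2}$.

(ii) If $h_k,h_k'$ belong to orthogonal frames, then $\langle h_k(0),h_k'(0)\rangle_{H^1}\to0$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{ext}]
Constants may depend on $\psi,\psi'$. Since $e^{it\Delta_M}$ is unitary,
\begin{equation}\label{disp}
\|e^{it\Delta}f\|_{L^\infty_xL^2_y}\les|t|^{-m/2}\|f\|_{L^1_xL^2_y}.
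\end{equation}
For $j=0,1$ we have
\begin{equation}\label{psi}
\|(1-\Delta)^j\psi_k\|_{L^2}+N_k^{m/2}\|(1-\Delta)^j\psi_k\|_{L^1_xL^2_y}\les N_k^{2j-1}.
\end{equation}

(i) By \eqref{psi}, $L\|P_Lh_k\|_V\les\min(L/N_k,N_k/L)$. So it suffices to treat $L=\lambda N_k$ for finitely many $\lambda$. If $|t-t_k|\geq S_0N_k^{-2}$, then Lemma \ref{loc} and \eqref{disp} give
\[
L^{1-d/2}\|P_Lh_k(t)\|_{L^\infty}\les_\lambda(R/S_0)^{m/2}+R^{-1}.
\]
Take $R=S_0^{1/2}$ and apply \eqref{V2}.

(ii) The inner product equals $\langle h_k(t_k'),\psi_k'\rangle_{H^1}$, and we may argue along subsequences. If $N_k/N_k'$ tends to $0$ or $\infty$, use \eqref{psi}. If $N_k\approx N_k'$ and $N_k^2|t_k-t_k'|\to\infty$, use \eqref{disp} and \eqref{psi}. In the remaining case the scales and times are equivalent, and $N_k\dist(z_k,z_k')\to\infty$. Apply Lemma \ref{comp} with $\rho=0$ to $h_k$, in the second frame. The limit vanishes at the time corresponding to $t_k$, because of the support of $\psi_k$. It therefore vanishes identically.
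\end{proof}

The next lemma says that the wave which enters a concentration point is unaffected by the earlier nonlinear evolution.

\begin{lemma}\label{incoming}
Let $u_k$ be solutions on $I_k=[0,T_k]$, with $T_k\to0$ and $\|u_k\|_{Y^1(I_k)}$ bounded. Consider a frame with $t_k\in I_k$ and $N_k^2t_k\to a\in[0,\infty]$, and pass to a subsequence with limit $U$ as in Lemma \ref{comp}. Let $U^-:=\lim_{s\downarrow-a}e^{-is\Delta}U(s)$. Then
\[
\langle u_k(0),h_k(0)\rangle_{H^1}\to\langle U^-,\psi\rangle_{\dot H^1}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{incoming}]
Let $s_k\to s$ and $\sigma_k$ be as in Lemma \ref{comp}. Apply that lemma with $\rho=0$ to $e^{i(t-\sigma_k)\Delta}u_k(\sigma_k)$. Every limit equals $U(s)$ at time $s$, so
\[
\langle u_k(\sigma_k),h_k(\sigma_k)\rangle_{H^1}=\langle e^{i(t_k-\sigma_k)\Delta}u_k(\sigma_k),\psi_k\rangle_{H^1}\to\langle e^{-is\Delta}U(s),\psi\rangle_{\dot H^1}.
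\]
If $a<\infty$, take $\sigma_k=0$. If $a=\infty$, take $s_k=-S$. By the equation and the second claim of Lemma \ref{weight}, the change of $\langle u_k,h_k\rangle_{H^1}$ over $[0,\sigma_k]$ is
\[
\les\int_{[0,\sigma_k]\times X}|u_k|^\al|D^1u_k||D^1h_k|\les\big(T_k+\|h_k\|_{Z([0,\sigma_k])}\big)^\delta,
\]
with a constant independent of $k$ and $S$. Let $k\to\infty$ and then $S\to\infty$, using Lemma \ref{ext} (i).
\end{proof}

\section{Proof of the main theorem}\label{proof}

\begin{proposition}\label{key}
For every $R$ there are $T_0>0$ and $C_0<\infty$ such that every solution with $|I|\leq T_0$ and $\|u\|_{L^\infty(I:H^1)}\leq R$ satisfies $\|u\|_{Z(I)}\leq C_0$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{main}]
By time reversal it suffices to consider $t\geq0$. The maximal solution is bounded in $H^1$ by the conservation laws. Propositions \ref{key} and \ref{lwp} (ii) bound its $Y^1$ norm by $C(\|\phi\|_{H^1})$ on every compact interval of existence of length at most $1$. Suppose that the lifespan $T_+$ is finite. Each $P_Nu(t)$ converges as $t\to T_+$, and $\sum_NN^2\sup_t\|P_Nu(t)\|_{L^2}^2<\infty$. So $u(t)$ converges in $H^1$, and Proposition \ref{lwp} (i) continues the solution, a contradiction. The other assertions follow from \eqref{V3} and Proposition \ref{lwp} (iii).
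\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Suppose that the proposition fails, and let $J$ be any positive integer. There are solutions $u_k$ on $I_k=[0,T_k]$, with $T_k\to0$ and $\|u_k\|_{L^\infty H^1}\leq R$, such that $I_k$ consists of $J$ consecutive intervals $I_k^j$ with $\|u_k\|_{Z(I_k^j)}=\eps_0(R)$. By Proposition \ref{lwp} (ii), $\|u_k\|_{Y^1(I_k^j)}\les R$ for large $k$. In particular $\|u_k\|_{Y^1(I_k)}$ is bounded. We will bound $J$ in terms of $R$, which is a contradiction. The positive constants $c,c_1,c_2,c_3,R_1$ below depend on $R$ but not on $J$.

(I) Concentration. Since $q>2$ and $\sum_N(N^{2/q}\|P_Nu_k\|_{L^q(I_k^j\times X)})^2\les R^2$, there is $N=N_k^j$ with
\[
N^2\|P_Nu_k\|_{L^q(I_k^j\times X)}^q\geq c.
\]
Sobolev's inequality gives $N^2|I_k^j|\geq c$, so $N_k^j\to\infty$. By \eqref{V2}, for large $k$ we have $|P_Nu_k|\geq cN^{(d-2)/2}$ at some point of $I_k^j\times X$. Call its spatial coordinate $z_k^j$. The equation gives $|\partial_tP_Nu_k|\les_RN^{(d+2)/2}$. So half of this lower bound persists on an interval $[t_k^j,t_k^j+c_1N^{-2}]\subseteq I_k^j$. By Lemma \ref{loc}, on that interval
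\begin{equation}\label{conc}
\|u_k(t)\|_{L^2(B(z_k^j,R_1/N))}\geq c_1N^{-1}.
\end{equation}

After passing to a subsequence, any two of the frames $(N_k^j,t_k^j,z_k^j)$ are equivalent or orthogonal. Choose one frame in each equivalence class, and label the classes $l=1,\dots,A$. Along a further subsequence, Lemmas \ref{comp} and \ref{incoming} apply in each chosen frame. They give Euclidean solutions $U^l$ and incoming waves $U^{l,-}$.

(II) The size of a class. Let $j$ belong to class $l$. In the coordinates of the chosen frame, the cylinder in \eqref{conc} converges along a subsequence to a cylinder of radius $R_1/\lambda$ and duration $c_1/\lambda^2$, for some $\lambda\in(0,\infty)$. On each time slice of it, $U^l$ has $L^2$ norm at least $c_1/\lambda$. By H\"older's inequality, the integral of $|U^l|^{q_*}$ over the cylinder is at least $c_2$, independently of $\lambda$. Different $j$ give cylinders with disjoint interiors. By Theorem \ref{RVV}, the class has at most $C(R)/c_2$ elements.

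(III) The number of classes. By \eqref{conc}, $\|U^l(0)\|_{L^q}\geq c$. Conservation of energy and Sobolev's inequality give $\|U^l(s)\|_{\dot H^1}\geq2c_3$ for all $s$, and hence $\|U^{l,-}\|_{\dot H^1}\geq2c_3$. Choose $\psi^l\in C_0^\infty(\R^d)$ with $\|\psi^l\|_{\dot H^1}=1$ and $|\langle U^{l,-},\psi^l\rangle_{\dot H^1}|\geq c_3$. By Lemma \ref{ext} (ii), the corresponding functions $h_k^l(0)$ are asymptotically orthonormal in $H^1$. Lemma \ref{incoming} and Bessel's inequality give
\[
Ac_3^2\leq\lim_{k\to\infty}\sum_{l=1}^A|\langle u_k(0),h_k^l(0)\rangle_{H^1}|^2\leq R^2.
\]
Together with (II), this bounds $J$.
\end{proof}

\section{Estimates on the cross-section}\label{cross}

It remains to prove Propositions \ref{Stric} and \ref{HL}. \emph{From now on we multiply the metric and the time variable by $N^2$}, keeping the names $M$, $X$, $I$ and the $L^2$ normalization. Thus $|I|\leq N^2$, and the frequencies $N$ and $L$ become $1$ and $\Lambda:=L/N$. We have $\theta=\Lambda^{-1}+N^{-1}$. The scale-invariant powers of $N$ in \eqref{S1}--\eqref{hl} disappear. Normal coordinates exist on balls of radius $100N$, and in them the first derivatives of the metric are $O(1/N)$. Fix a cover of $M$ by unit balls $B$ whose doubles overlap boundedly.

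The first lemma is the dispersive estimate of \cite{BGT}. We include a proof because $M$ may be noncompact.

\begin{lemma}\label{bgt}
For $|t|\leq N$, the kernel of $e^{it\Delta_M}\eta(\sqrt{-\Delta_M}/2)^2$ is $O((1+|t|)^{-3/2})$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bgt}]
The bound $O(1)$ is Bernstein's inequality. In this proof only we return to the original scale. We must bound the kernel of $\mu(\sqrt{-\Delta_M})$ by $C|t|^{-3/2}$, where $\mu(\lambda)=e^{-it\lambda^2}\eta(\lambda/(2N))^2$ and $|t|\leq1/N$. Let $\chi(s)=\eta(s/20)$. By non-stationary phase, $(1-\chi)\widehat\mu$ is bounded in the Schwartz class. By \eqref{ell} it contributes $O(1)$ to the kernel. The rest of the operator is
\[
-\frac1\pi\int_0^\infty(\chi\widehat\mu)'(s)\frac{\sin(s\sqrt{-\Delta_M})}{\sqrt{-\Delta_M}}\,ds.
\]
Let $r=\dist(y,y')$. By Hadamard's construction \cite[Section 17.4]{Ho}, for $0<s\leq40$ the wave kernel here has the form
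\[
a_0(y,y')\frac{\delta_0(s-r)}{4\pi r}+a_1(s,y,y')\mathbf 1_{r<s},
\]
with $a_0,a_1,\partial_sa_1$ bounded. The construction is local and involves finitely many derivatives of the metric, so these bounds are uniform on $M$. Up to $O(1)$, the first term contributes a bounded multiple of $\widehat\mu\,'(r)/r$. This is a constant multiple of the kernel of $\mu(\sqrt{-\Delta})$ on $\R^3$, so it is $O(|t|^{-3/2})$. After integration by parts, the second term contributes $O(\|\widehat\mu\|_{L^\infty})=O(|t|^{-1/2})$.
\end{proof}

Let $v$ be a free solution on $M$ of frequency $\leq2$ and norm $\leq1$, and let $|J|\les N$. The $TT^*$ argument, with the inequalities of Young and Hardy--Littlewood--Sobolev, gives
\begin{equation}\label{strM}
\|v\|_{L^2(J:L^{12}(M))}+\|v\|_{L^{10/3}(J\times M)}\les1.
\end{equation}
In the same way, if $m=1$ and $f$ has $y$-frequency $\leq2$, then
\begin{equation}\label{strX}
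\|e^{it\Delta}f\|_{L^3(J\times X)}\les\|f\|_{L^2}.
\end{equation}

Write $\mathcal Dw:=(w,\Lambda^{-1}\nabla_yw)$.

\begin{lemma}\label{bilM}
Let $v,w$ be free solutions on $M$ of norm $\leq1$, with frequencies $\leq2$ and $\leq2\Lambda$, and let $|J|\leq N$. Then $\int_{J\times M}|v|^2|\mathcal Dw|^2\les1$. If $w$ has frequency in $[\Lambda/4,2\Lambda]$, the integral is $\les\theta^{1/6}$.
\end{lemma}

\begin{proof}[Proof of Lemma \ref{bilM}]
Cover $J$ by consecutive unit intervals $J_i$, and set
\[
\mu_{i,B}:=\int_{J_i\times B}|\mathcal Dw|^2,\qquad\nu_{i,B}:=\sup_{J_i\times B}|v|^2.
\]
By \eqref{ell}, the equation $\partial_tv=i\Delta_Mv$, Minkowski's inequality and \eqref{strM},
\[
\sum_i\|\nu_{i,\cdot}\|_{\ell^6}\les\sum_i\sum_{j\leq4}\int_{J_i}\|\Delta_M^jv\|_{L^{12}}^2\,dt\les1.
\]
Since $\sum_B\mu_{i,B}\les1$, H\"older's inequality bounds the integral by $C\sup\mu_{i,B}^{1/6}$. It remains to show that $\mu_{i,B}\les\theta$ in the second case.

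Let $r$ be the distance to the center of $B$, and let $\varphi:=\eta(r/N)\sqrt{1+r^2}$. Then $|\nabla\varphi|+|\Delta_M^2\varphi|\les1$ and $\nabla^2\varphi\geq c\mathbf 1_{2B}-C/N$. The virial identity
\[
\frac d{dt}\,2\,\mathrm{Im}\int_M\overline w\,\nabla\varphi\cdot\nabla w=4\int_M\nabla^2\varphi(\nabla w,\nabla\overline w)-\int_M(\Delta_M^2\varphi)|w|^2
\]
gives $\int_{J_i\times2B}|\nabla w|^2\les\Lambda+\Lambda^2/N=\Lambda^2\theta$. Likewise $w':=(-\Delta_M)^{-1}w$ satisfies $\int_{J_i\times2B}|\nabla w'|^2\les\Lambda^{-2}\theta$. Finally,
\[
\int_{J_i\times M}\eta(r)|w|^2=\int_{J_i\times M}\big(\eta(r)\nabla\overline w+\overline w\,\nabla\eta(r)\big)\cdot\nabla w'\les\theta+\Lambda^{-1}.\qedhere
\]
\end{proof}

We now use the following theorem of Du and Zhang \cite[Corollary 1.7]{DZ}. Let $1\leq\kappa\leq d+1$. Let $\Omega$ be a union of lattice unit cubes in a ball of radius $R\geq1$ in $\R^{1+d}$, and assume that every ball of radius $s\geq1$ contains at most $ns^\kappa$ of these cubes. If $\widehat f$ is supported in the unit ball of $\R^d$, then
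\begin{equation}\label{dz}
\|e^{it\Delta}f\|_{L^2(\Omega)}^2\les_\eps n^{2/(d+1)}R^{\kappa/(d+1)+\eps}\|f\|_{L^2}^2.
\end{equation}
A \emph{cell} is a set $Q\times B\subseteq\R\times X$, where $Q$ is a lattice unit cube in the variables $(t,x)$ and $B$ is a ball of our cover.

\begin{lemma}\label{thin}
There is $c_0=c_0(d)>0$ with the following property. Let $\Omega$ be a union of cells, at most $n\geq1$ of them over each $Q$. If $u$ is a free solution on $X$ of frequency $\les1$ and norm $\leq1$, and if $1\leq|J|\leq N^2$, then
\[
\int_{\Omega\cap(J\times X)}|u|^2\les n|J|^{1-c_0}.
\]
\end{lemma}

\begin{proof}[Proof of Lemma \ref{thin}]
Let $r:=|J|^{1/4}$, so that $r/N\leq1/r$. Cover $J\times X$ by cylinders of duration and radius $r$ whose doubles overlap boundedly. Fix one of them, and let $\mu^2$ be the integral of $|u|^2+|\nabla u|^2+|\nabla^2u|^2$ over its double. Multiply $u$ by a spacetime cutoff adapted to the cylinder. Normal coordinates on $M$ turn the product into a function $w$ on $\R^{1+d}$. In these coordinates the coefficients of the two Laplacians differ by $O(r/N)$. Therefore
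\[
\|\nabla w\|_{L^2}\les\mu,\qquad\|(i\partial_t+\Delta_{\R^d})w\|_{L^1_tL^2_z}\les r^{-1/2}\mu.
\]
Let $H\geq1$. The part of $w$ with Euclidean frequency above $H$ has $L^2$ norm $\les\mu/H$. For the other part we use the Duhamel formula, Minkowski's inequality and \eqref{dz}, after parabolic rescaling by $H$. The rescaled part of $\Omega$ lies in a ball of radius $CH^2r$, and has $\les H^Cns^{m+1}$ unit cubes in each ball of radius $s$. Since $(m+1)/(d+1)=1-3/(d+1)$, the integral of $|u|^2$ over the part of $\Omega$ in the cylinder is
\[
\les\big(H^{-2}+nH^Cr^{-2/(d+1)}\big)\mu^2.
\]
Let $H$ be a small power of $r$, and sum over the cylinders using $\sum\mu^2\les|J|$.
\end{proof}

\section{Transversal interactions}\label{trans}

Two subsets of $\R^m$ are \emph{$K$-transversal} if they lie in balls of radius $K/100$ whose centers are at distance $K$. The next lemma is a form of the main $L^2$ estimate of Wolff and Tao \cite{Wo,T1,T2}. Its proof follows the wave table construction of \cite{T1}; see also \cite{Be,Ca}.

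\begin{lemma}\label{table}
Let $|\xi_0-\xi_1|=K$, and let $P$ be the multiplier on $\R^m$ with symbol $\eta(100|\xi-\xi_0|/K)$. Let $w=e^{it\Delta_x}g$, where $g$ takes values in a Hilbert space, $\|g\|_{L^2(\R^m)}=1$, and $\widehat g$ is supported in $B(\xi_1,K/100)$. Let $J,J'$ be intervals of length $\tau\geq\tau_0K^{-2}$ at distance between $\tau$ and $2\tau$, where $\tau_0$ is a large constant. Then there is a self-adjoint operator $0\leq\Pi\leq1$ on $L^2(\R^m)$ such that, for all $f$,
\[
\int_{J\times\R^m}|w|^2|e^{it\Delta_x}P\Pi f|^2+\int_{J'\times\R^m}|w|^2|e^{it\Delta_x}P(1-\Pi)f|^2\les K^{-1}\tau^{-\frac{m-1}2}\|f\|_{L^2}^2.
\]
\end{lemma}

By expansion in an orthonormal basis, $f$ may be Hilbert space valued as well.

\begin{proof}[Proof of Lemma \ref{table}]
By the symmetries we may assume that $K=1$, $\xi_1=0$ and $0\in J$. Let $\ell:=\tau^{1/2}$. Choose a Schwartz function $\varphi$ with $\widehat\varphi$ supported in $[-1,1]^m$ and $\sum_{k\in\Z^m}|\widehat\varphi(\xi-k)|^2=1$. The functions
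\[
\varphi_T(x):=\ell^{-m/2}e^{ix\cdot\xi_T}\varphi((x-x_T)/\ell),\qquad T=(x_T,\xi_T)\in\ell\Z^m\times\ell^{-1}\Z^m,
\]
form a Parseval frame. Write $f_T,g_S$ for the coefficients of $f,g$. Put $u_T:=e^{it\Delta_x}P\varphi_T$ and $w_S:=e^{it\Delta_x}\varphi_S$. Let $\mathcal P$ be the set of $p=(t,x)\in\ell\Z^{1+m}$ with $\dist(t,J)\leq\ell$, and define $\mathcal P'$ in the same way from $J'$. Set
\[
\chi_T(p):=\Big(1+\frac{|x-x_T-2t\xi_T|}\ell\Big)^{-10m},\qquad a_T:=\sum_{p\in\mathcal P}\sum_S\chi_T(p)\chi_S(p)|g_S|^2,
\]
and define $a_T'$ using $\mathcal P'$. We take $\Pi f:=\sum_{a_T\leq a_T'}f_T\varphi_T$. The two integrals are treated in the same way, and we consider the first.

For $p\in\mathcal P$ let $\psi_p$ be a Schwartz function centered at $p$ at scale $\ell$. We choose it of modulus at least $1$ on the cube of side $\ell$ about $p$, with spacetime Fourier support in a ball of radius $O(1/\ell)$ about $0$. The usual decay of wave packets gives
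\begin{equation}\label{t1}
\|\psi_pu_T\overline{w_S}\|_{L^2(\R^{1+m})}^2\les\ell^{1-m}\chi_T(p)^2\chi_S(p)^2.
\end{equation}
We only consider $S,T$ with $g_S\neq0$ and $u_T\neq0$. Fix $(\sigma,\zeta)\in\R^{1+m}$, and let $b:=|\zeta|^2-\sigma$. If $(\sigma,\zeta)$ lies in the Fourier support of $\psi_pu_T\overline{w_S}$, then
\begin{equation}\label{t2}
\xi_T-\xi_S=\zeta+O(1/\ell),\qquad2\xi_T\cdot\zeta=b+O(1/\ell).
\end{equation}
We claim that
\begin{equation}\label{t3}
\sum_{(T,S)\text{ satisfying }\eqref{t2}}a_T'\chi_T(p)\chi_S(p)\les1.
\end{equation}
Assume that the sum is not empty. For fixed $T$, the sum of $\chi_S(p)$ over the admissible $S$ is $O(1)$. Let $p'=(t',x')\in\mathcal P'$, so that $|t'-t|\approx\ell^2$. Summing first over $x_T$ and then over the admissible $\xi_T$, we get
\begin{align*}
\sum_T\chi_T(p)\chi_T(p')&\les\sum_{\xi_T}\Big(1+\frac{|x'-x-2(t'-t)\xi_T|}\ell\Big)^{-10m}\\
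&\les\Big(1+\frac{|(x'-x)\cdot\zeta-(t'-t)b|}\ell\Big)^{-2}.
\end{align*}
Let $S'$ be any index with $g_{S'}\neq0$. Multiply the last bound by $\chi_{S'}(p')$ and sum over $x'$. The result is
\[
\les\big(1+\ell^{-1}|e+t'(2\xi_{S'}\cdot\zeta-b)|\big)^{-2},
\]
with $e$ independent of $t'$. Both $\zeta$ and $\xi_T-\xi_{S'}$ are within $1/20$ of the unit vector $\xi_0$. Hence \eqref{t2} gives $|2\xi_{S'}\cdot\zeta-b|\geq1$, and the sum over $t'\in\ell\Z$ is $O(1)$. Since $\sum|g_{S'}|^2=1$, this proves \eqref{t3}.

Now apply Plancherel's theorem, and at each $(\sigma,\zeta)$ apply Cauchy--Schwarz with the weights $a_T\chi_T(p)\chi_S(p)$. Since $a_T\leq a_T'$, the bounds \eqref{t1} and \eqref{t3} give
\[
\int|\psi_p|^2|w|^2|e^{it\Delta_x}P\Pi f|^2\les\ell^{1-m}\sum_{T,S}a_T^{-1}\chi_T(p)\chi_S(p)|f_T|^2|g_S|^2.
\]
The sum of the right side over $p\in\mathcal P$ is at most $\ell^{1-m}\|f\|_{L^2}^2$.
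\end{proof}

\begin{proposition}\label{asym}
Let $u,v$ be free solutions on $X$ of norm $\leq1$, whose $x$-frequencies are $K$-transversal.

(i) If $m\geq2$ and $\al<a\leq2$, or if $m=1$ and $a=2$, then
\begin{equation}\label{as1}
\int_{\R\times\R^m}\|v(t,x)\|_{L^2(M)}^a\|u(t,x)\|_{L^2(M)}^2\,dxdt\les_aK^{ma/2-2}.
\end{equation}

(ii) If $m\geq2$, there is $b=b(d)\in(0,\al)$ such that, if $u,v$ have frequency $\leq2$ and $K\les1$,
\begin{equation}\label{as2}
\int_{I\times X}|v|^b|u|^2\les K^{-2}.
\end{equation}
\end{proposition}

\begin{proof}[Proof of Proposition \ref{asym}]
The norms in \eqref{as1} are unchanged if $e^{it\Delta}$ is replaced by $e^{it\Delta_x}$. For $m=1$, \eqref{as1} is then the classical one-dimensional bilinear estimate, applied to the components in an orthonormal basis of $L^2(M)$. It follows from Plancherel's theorem, and needs only that the $x$-frequencies are at distance $\gtrsim K$.

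Let $m\geq2$, and choose $P$ as in Lemma \ref{table} with $Pu=u$. Let $W\geq0$ be a bounded weight on $\R\times X$ which vanishes outside a bounded time interval. Put $Sf:=W^{1/2}e^{it\Delta}Pf$ and $S_J:=\mathbf 1_JS$. In (ii) we restrict $S$ to functions of $y$-frequency $\leq2$. This space is preserved by $\Pi$, which acts only in $x$.

Decompose $SS^*$ using a Whitney decomposition of the $(t,t')$ plane relative to the diagonal, stopped at length $\tau_0K^{-2}$. For a Whitney square $J\times J'$ of side $\tau$,
\[
\|S_JS_{J'}^*\|\leq\big(\|S_J\Pi\|+\|S_{J'}(1-\Pi)\|\big)\|S\|.
\]
Let $e_\tau$ bound the bracket for all squares of side $\tau$. Each $J$ occurs in boundedly many squares, so $\|S\|^2\les K^{-2}\|W\|_{L^\infty}+\|S\|\sum_\tau e_\tau$. Thus
\begin{equation}\label{tt}
\|S\|\les K^{-1}\|W\|_{L^\infty}^{1/2}+\sum_\tau e_\tau,\qquad\tau\in\{2^j\tau_0K^{-2}:j\geq0\}.
\end{equation}

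(i) Take $W=\|v(t,x)\|_{L^2(M)}^a\les K^{ma/2}$ on an arbitrary bounded interval. By H\"older's inequality, conservation of mass and Lemma \ref{table},
\[
e_\tau^2\les\tau^{1-a/2}\big(K^{-1}\tau^{-(m-1)/2}\big)^{a/2}=K^{-a/2}\tau^{1-a/\al}.
\]
Since $a>\al$, \eqref{tt} gives \eqref{as1}.

(ii) Take $W=\mathbf 1_I|v|^b\les1$, with $\al/2\leq b<\al$. Only $1\leq\tau\leq N^2$ occur. For a lattice unit cube $Q$ put $\rho_Q:=\sum_B\sup_{Q\times B}|v|^2$. For $(t,x)\in Q$, Sobolev's inequality and \eqref{ell} give
\[
\rho_Q\les\sum_{|\beta|,j\leq d}\int_{[-1,1]^{1+m}}\|\partial_{t,x}^\beta\Delta_M^jv((t,x)+h)\|_{L^2(M)}^2\,dh=:|w(t,x)|^2.
\]
The right side is the squared norm of a Hilbert space valued free wave $w$ on $\R^m$, of mass $\les1$ and with the same $x$-frequencies as $v$. Choose $\Pi$ for this $w$.

Let $\eps:=\tau^{-c_0/2}$, and let $\Omega$ be the union of the cells with $\sup_{Q\times B}|v|^2>\eps\rho_Q$. There are at most $1/\eps$ of them over each $Q$. We have $|v|^2\les|w|^2$ everywhere, and $|v|^2\les\eps|w|^2$ outside $\Omega$. Let $u':=e^{it\Delta}P\Pi f$ with $\|f\|_{L^2}=1$. Lemma \ref{thin} gives $\int_{\Omega\cap(J\times X)}|u'|^2\les\eps\tau$. Apply H\"older's inequality separately on $\Omega$ and on its complement. This yields
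\[
\int_{J\times X}|v|^b|u'|^2\les\big(\eps^{1-b/2}+\eps^{b/2}\big)K^{-b/2}\tau^{1-b/\al}.
\]
The same bound holds on $J'$ with $1-\Pi$. Since $\al\leq4/3$, the bracket is $\les\tau^{-c_0\al/8}$. If $b$ is close enough to $\al$, the sum in \eqref{tt} converges and \eqref{as2} follows.
\end{proof}

\section{Proof of Propositions \ref{Stric} and \ref{HL}}\label{last}

We first combine the estimates in the two factors. For a cube $\omega\subseteq\R^m$, let $u_\omega$ be the sharp restriction of $u$ to $x$-frequencies in $\omega$. Two cubes of a grid are \emph{far} if their distance is at least $1000m$ times their side, and \emph{near} otherwise. Far cubes are $K$-transversal, where $K$ is the distance between their centers.

Let $H_1,H_2\subseteq L^2(M)$ be spectral subspaces of bounded frequency, and let $\mathcal E$ be either $\mathcal D$ or the identity. Assume that
\begin{equation}\label{hyp}
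\frac1\sigma\int_0^\sigma\int_M|e^{it\Delta_M}g|^a|\mathcal Ee^{it\Delta_M}f|^2\leq A(\sigma),\qquad0<\sigma\leq N,
\end{equation}
for all unit vectors $f\in H_1$ and $g\in H_2$. For $K\in2^\Z$ put
\[
\sigma_K:=\min(N,K^{-2}),\qquad\Psi(K):=A(\sigma_K)K^{ma/2-2}.
\]
Note that $\sigma_K\geq K^{-1}$ when $1/N\leq K\leq1$.

\begin{lemma}\label{freeze}
Let $u,v$ be free solutions on $X$ of norm $\leq1$, with data in $L^2(\R^m:H_1)$ and $L^2(\R^m:H_2)$. Assume that all their $x$-frequencies lie in one cube of side $K_1\in2^\Z$. Let $\mathcal Q:=\int_{I\times X}|v|^a|\mathcal Eu|^2$.

(i) If $m\geq2$, $\al<a\leq2$ and $K_1\geq1/N$, then for every $\eps>0$
\[
\mathcal Q\les_{a,\eps}\sum_{1/N\leq K\leq K_1}(K_1/K)^\eps\Psi(K).
\]

(ii) If $m=1$ and $a=2$, then for every $K_0\in2^\Z$
\[
\mathcal Q^{1/2}\les\big(A(\sigma_{K_0})(|I|+N)K_0\big)^{1/2}+\sum_{K_0\leq K\leq K_1}\Psi(K)^{1/2}.
\]
\end{lemma}

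\begin{proof}[Proof of Lemma \ref{freeze}]
Suppose first that the $x$-frequencies lie in a cube of side $\les K$. By Galilean invariance we center it at the origin. With $\sigma=\sigma_K$, the free solutions $u_j:=(i\sigma\Delta_x)^ju$ have norm at most $C^j$. For $0\leq t-s\leq\sigma$,
\[
u(t,x)=\sum_{j\geq0}\frac{((t-s)/\sigma)^j}{j!}\,e^{i(t-s)\Delta_M}u_j(s,x),
\]
and similarly for $v$. Apply \eqref{hyp} to each pair of terms at fixed $(s,x)$, and integrate over $x$ and over $s\in I':=I-[0,\sigma]$. By subadditivity,
\[
\mathcal Q^{1/2}\leq\sum_{j,k}\frac{A(\sigma)^{1/2}}{j!\,(k!)^{a/2}}\Big(\int_{I'\times\R^m}\|v_k(s,x)\|_{L^2(M)}^a\|u_j(s,x)\|_{L^2(M)}^2\Big)^{1/2}.
\]
Bernstein's inequality in $x$ now gives
\begin{equation}\label{f1}
\mathcal Q\les A(\sigma_K)(|I|+N)K^{ma/2}.
\end{equation}
If the two sets of $x$-frequencies are also transversal at a scale $\approx K$, or at distance $\approx K$ when $m=1$, then \eqref{as1} gives
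\begin{equation}\label{f2}
\mathcal Q\les\Psi(K).
\end{equation}

For (ii), expand the product $v\,\mathcal Eu$ by a Whitney decomposition in frequency, as in \cite{TVV}, stopped at length $K_0$. Use \eqref{f2} for the separated pairs and \eqref{f1} for the remaining ones. Sum over the pairs of each size by Cauchy--Schwarz.

For (i) the expression is not bilinear, so we use a pointwise decomposition in the manner of \cite{BG}. Let $\Gamma(K)$ be the best bound for $\mathcal Q$ over cubes of side $K$. Fix a large dyadic $\lambda$. Divide such a cube into cubes $\omega$ of side $cK/\lambda$, where $c=c(m)$ is so small that near pairs lie in a cube of side $K/\lambda$. We claim that
\[
|v|^a|\mathcal Eu|^2\leq C\sum_{\omega,\omega'\text{ near}}|v_\omega|^a|\mathcal Eu_{\omega'}|^2+C_\lambda\sum_{\omega,\omega'\text{ far}}|v_\omega|^a|\mathcal Eu_{\omega'}|^2,
\]
with $C$ independent of $\lambda$. At a given point, let $\omega_1$ maximize $|v_\omega|$ and let $\omega_2$ maximize $|\mathcal Eu_\omega|$. The pieces of $v$ far from $\omega_2$ are covered by the second sum, because $|\mathcal Eu|\leq C_\lambda|\mathcal Eu_{\omega_2}|$. The other pieces add up to at most $C|v_{\omega_1}|$. Splitting $u$ into the pieces near and far from $\omega_1$ proves the claim.

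Orthogonality and \eqref{f2} now give $\Gamma(K)\leq C'\Gamma(K/\lambda)+C_{\lambda,a}\Psi(K)$, with $C'$ independent of $\lambda$. Choose $\lambda$ with $\lambda^\eps\geq C'$, and iterate until $1/N\leq K<\lambda/N$. At that scale $\Gamma(K)\les_\lambda\Psi(K)$, by \eqref{f1} and $|I|\leq N^2$.
\end{proof}

For a grid of cubes of side $K$ we will also use the elementary bound
\begin{equation}\label{sq}
|u|^2\les\sum_\omega|u_\omega|^2+\sum_{\omega,\omega'\text{ far}}|u_\omega u_{\omega'}|.
\end{equation}

\begin{proof}[Proof of Proposition \ref{Stric}] There are two cases.

{\bf Case 1:} $m\geq2$. Since $|u|\les1$, it suffices to prove \eqref{S3}. Let $H_1=H_2$ consist of the functions of frequency $\leq2$, let $\mathcal E$ be the identity, and let $\al<a\leq2$. Recall that $\al\leq4/3$. By \eqref{strM} and the inequalities of Bernstein and H\"older, \eqref{hyp} holds with $A(\sigma)=C\sigma^{-3\al/4}$. Since $m\al/2-2=-\al/2$, we get $\Psi(K)\les K^{\al/4}$ for $1/N\leq K\leq1$. For a grid of side $K$ in this range, Lemma \ref{freeze} (i) and Minkowski's inequality give
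\[
\int_{I\times X}\Big(\sum_\omega|u_\omega|^2\Big)^{1+a/2}\les_aK^{\al/4}.
\]
For far cubes, \eqref{as2} and Cauchy--Schwarz give $\int_{I\times X}|u_\omega u_{\omega'}|^{1+b/2}\les K^{-2}$. By \eqref{sq}, for $0<\lambda\leq1$,
\[
G(\lambda):=\lambda^2\,\big|\{(t,z)\in I\times X:|u|>\lambda\}\big|\les_a\lambda^{-a}K^{\al/4}+\lambda^{-b}K^{-C},
\]
where $C$ depends only on $d$.

If $\lambda\leq N^{-4/\al}$, we use instead $G(\lambda)\leq|I|\leq\lambda^{-\al/2}$. Otherwise take $K\approx\lambda^\kappa$, where $0<\kappa\leq\al/4$ satisfies $b+C\kappa<\al$. Then fix $a>\al$ with $a-\kappa\al/4<\al$. In all cases $G(\lambda)\les\lambda^{-\al+\delta}$. Together with $|u|\les1$, this proves \eqref{S3} for some $p<q$.

{\bf Case 2:} $m=1$, so that $q=4$. Let $T:=|I|/N^2+1/N$. By Lemma \ref{bilM}, \eqref{hyp} holds for frequencies $\leq2$ with $a=2$ and $A(\sigma)=C/\sigma$. Thus $\Psi(K)\les(NK)^{-1}+K$. Apply Lemma \ref{freeze} (ii) with $K_0\approx N^{-1}T^{-1/2}$. For a grid of side $K\leq1$ we get
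\begin{equation}\label{c1}
\sum_\omega\|u_\omega\|_{L^4(I\times X)}^2\les T^{1/4}+K^{1/2}.
\end{equation}
The choice $K=1$ gives \eqref{S1}. For far $\omega,\omega'$ let $h:=\min(|u_\omega u_{\omega'}|,\beta^2)$. We will show that
\begin{equation}\label{c2}
\|h\|_{L^2(I\times X)}^2\les K^{-3/4}(\beta^2+T^{1/2})^{1/4}.
\end{equation}
Then \eqref{S2} follows from \eqref{sq}--\eqref{c2}, with $K$ a small power of $\beta+T$.

Cover $I$ by $\les TN$ consecutive intervals $I_j$ of length $N$. Consider the boxes $Q=I_j\times[kN,(k+1)N)\times M$, and call those with a given $j$ a \emph{row}. By H\"older's inequality,
\begin{equation}\label{c3}
\|h\|_{L^2}^2\leq\Big(\sum_Q\|u_\omega\|_{L^3(Q)}^2\|u_{\omega'}\|_{L^3(Q)}^2\Big)^{3/4}\Big(\sum_Q\|h\|_{L^\infty(Q)}^2\Big)^{1/4}.
\end{equation}
Apply \eqref{strX} and the Duhamel formula to $\eta(x/N-k)u_\omega$. This gives
\[
\|u_\omega\|_{L^3(Q)}^2\les N^{-1}\int_{I_j}\int_{|x-kN|\leq2N}\rho_\omega,\qquad\rho_\omega(t,x):=\|u_\omega\|_{L^2(M)}^2+\|\partial_xu_\omega\|_{L^2(M)}^2.
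\]
By \eqref{as1}, the first sum in \eqref{c3} is therefore
\[
\les\sup_{t',x'}\int_{\R^2}\rho_\omega(t,x)\rho_{\omega'}(t+t',x+x')\,dxdt\les K^{-1}.
\]

For the second sum, choose points $(t_Q,z_Q)\in Q$ in finitely many boxes. Then $u_\omega(t_Q,z_Q)=\langle u_\omega(0),k_Q\rangle$, where
\[
k_Q:=e^{-it_Q\Delta}\eta(-i\partial_x/2)\,\eta(\sqrt{-\Delta_M}/2)\,\delta_{z_Q}.
\]
Let $G_{jj'}$ be the block of the Gram matrix of the $k_Q$ which corresponds to rows $j$ and $j'$. Each entry is a bounded kernel on $M$ times the kernel of $e^{it\partial_x^2}\eta(-i\partial_x/2)^2$. The latter is $O(|t|^{-1/2})$, and it is $O((1+|x|/N)^{-2})$ when $|t|\leq N$.

By Schur's test, $\|G_{jj}\|_{\ell^2\to\ell^2}\les1$. The same bound holds for every $G_{jj'}$, because Gram matrices are positive. For $|j-j'|\geq2$ the entries are $O((N|j-j'|)^{-1/2})$. Interpolation gives
\[
\|G_{jj'}\|_{\ell^{4/3}\to\ell^4}\les(N|j-j'|)^{-1/4}.
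\]
This sequence has $\ell^2$ norm $\les T^{1/4}$ on the range $2\leq|j-j'|\les TN$. By Young's inequality,
\[
\Big\|\sum_Qc_Qk_Q\Big\|_{L^2}\les\|c\|_{\ell^2}+T^{1/8}\|c\|_{\ell^{4/3}}.
\]
Put $e_Q:=\min(|u_\omega(t_Q,z_Q)|,\beta)$, and take $|c_Q|=e_Q^3$ with suitable phases. We obtain
\[
\|e\|_{\ell^4}^4\les\beta\|e\|_{\ell^4}^2+T^{1/8}\|e\|_{\ell^4}^3,\qquad\text{so}\qquad\|e\|_{\ell^4}^4\les\beta^2+T^{1/2}.
\]
The same holds for $\omega'$, and $h^2\leq\min(|u_\omega|,\beta)^4+\min(|u_{\omega'}|,\beta)^4$. Since the points were arbitrary, this proves \eqref{c2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{HL}]
The components of $\Lambda^{-1}\nabla_xu$ are free solutions of the same kind as $u$. So it suffices to prove that $\mathcal Q_\al\les\theta^\delta$, where
\[
\mathcal Q_a:=\int_{I\times X}|v|^a|\mathcal Du|^2.
\]
Let $a=2$ if $m=1$, and let $\al<a\leq(\al+4/m)/2$ if $m\geq2$. Then $ma/2-2\leq-\al/4$. We first show that
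\begin{equation}\label{plus}
\mathcal Q_a\les_a\theta^\delta,\qquad\text{with $\delta$ independent of $a$}.
\end{equation}
Split $u$ at $x$-frequency $R:=1000\,\theta^{-\kappa}$, where $\kappa\in(0,1/2)$ is small.

Each dyadic shell $|\xi|\approx K\geq R$ is a union of $O(1)$ sets which are transversal, at scale $\approx K$, to the $x$-frequencies of $v$. We have $|v|\les\|v\|_{L^2(M)}$ and $\|\mathcal Du\|_{L^2(M)}\les\|u\|_{L^2(M)}$. By \eqref{as1}, these shells contribute $\les_aR^{-\al/4}$ in total.

Consider the part of $u$ with $|\xi|\leq R$. If $R\leq\Lambda/4$, its $y$-frequency lies in $[\Lambda/4,2\Lambda]$. If $R>\Lambda/4$, then $\theta\gtrsim1$. In both cases Lemma \ref{bilM} and H\"older's inequality give \eqref{hyp} with $\mathcal E=\mathcal D$ and $A(\sigma)=C(\theta^{1/6}/\sigma)^{a/2}$.

If $m\geq2$, then $\Psi(K)\les\theta^{a/12}K^{2(a/\al-1)}$ for $1/N\leq K\leq1$. We apply Lemma \ref{freeze} (i) with $\eps=a/\al-1$. If $m=1$, then $\Psi(K)\les\theta^{1/6}((NK)^{-1}+K)$. We apply Lemma \ref{freeze} (ii) with $K_0=1/N$. Either way, this part contributes $\les_aR^C\theta^{\al/12}$, with $C=C(d)$. Taking $\kappa$ small proves \eqref{plus}.

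For $m=1$ the proof is complete. For $m\geq2$ let $a_-:=p-2<\al$, with $p$ as in \eqref{S3}. That estimate, used at both frequencies, together with \eqref{ell2} and H\"older's inequality gives $\mathcal Q_{a_-}\les\Lambda^C$. Also $\mathcal Q_{a_-}\les|I|\leq N^2$. Thus $\mathcal Q_{a_-}\les\theta^{-C}$, and
\[
\mathcal Q_\al\leq\mathcal Q_a^{1-\vartheta}\mathcal Q_{a_-}^\vartheta\les_a\theta^{\delta(1-\vartheta)-C\vartheta},\qquad\vartheta:=\frac{a-\al}{a-a_-}.
\]
The exponent is positive when $a$ is fixed close enough to $\al$.
\end{proof}

\end{document}
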